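\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\F{\mathbb{F}}
\newcommand\cA{\mathcal{A}}
\newcommand\cL{\mathcal{L}}
\newcommand\cN{\mathcal{N}}
\newcommand\cO{\mathcal{O}}
\newcommand\fn{\mathfrak{n}}
\newcommand\se{\mathsf{e}}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\Mod{Mod}
\DeclareMathOperator\Aut{Aut}
\DeclareMathOperator\Out{Out}
\DeclareMathOperator\Push{Push}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\ind{ind}
\newcommand\reg{\mathrm{reg}}

\begin{document}
\title[Non-simple loops and pseudo-Anosov maps]{Detecting non-simple loops and pseudo-Anosov maps via homology of finite covers}
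\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a compact orientable surface of negative Euler characteristic. We prove that if $\gamma\in\pi_1(S)$ is not a power of a simple loop, then $\pi_1(S)$ has an integral linear representation in which every simple loop has finite order and $\gamma$ has infinite order. More generally, we construct a sequence of integral representations of the mapping class group in which all Dehn twists have finite order, and in which every mapping class with a pseudo-Anosov piece eventually has infinite order. This is the behavior that Andersen, Masbaum, and Ueno conjectured for quantum representations; our representations come instead from homology of finite covers. We also prove that a loop is a power of a simple loop if and only if, in every finite cover, its lifts lie in the rational span of the lifts of simple loops.
\end{abstract}

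\maketitle

\section{Introduction}
\subsection{Main results}
Throughout, $S$ is a compact, connected, oriented surface with $\chi(S)<0$, with or without boundary, and $\pi=\pi_1(S)$. A nontrivial element of $\pi$ is \emph{simple} if it is freely homotopic to an embedded circle; boundary-parallel loops count as simple.

Koberda and Santharoubane \cite{KS} proved that $\pi$ has a linear representation with infinite image in which all simple elements have finite order. We determine exactly which elements can have infinite order in such a representation.

\begin{thm}\label{thm:loops}
There is a sequence of representations $\rho_r\colon\pi\to\GL_{d_r}(\Z)$ such that, for every $\gamma\in\pi$:
\begin{enumerate}
\item If $\gamma$ is a power of a simple element, then $\rho_r(\gamma)$ has finite order for all $r$.
\item Otherwise, $\rho_r(\gamma)$ has spectral radius greater than $1$, and hence infinite order, for all $r\gg0$.
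\end{enumerate}
\end{thm}

The dependence of $r$ on $\gamma$ cannot be removed. If $s$, $t$, and $st$ are the boundary loops of an essential pair of pants, then $s^Nt^N$ is not a power of a simple element for $N\geq2$. However, any one representation in which $s$ and $t$ have finite order kills $s^Nt^N$ for suitable $N$.

We deduce Theorem \ref{thm:loops} from a result about the whole mapping class group $\Mod(S)$, whose elements fix $\partial S$ pointwise. A \emph{multitwist} is a product of powers of Dehn twists about disjoint curves, which may be boundary-parallel. By the Nielsen--Thurston classification, a mapping class \emph{has a pseudo-Anosov piece} exactly when none of its positive powers is a multitwist.

\begin{thm}\label{thm:mcg}
There is a sequence of representations $\rho_r\colon\Mod(S)\to\GL_{d_r}(\Z)$ such that, for every $f\in\Mod(S)$:
\begin{enumerate}
\item If $f$ has no pseudo-Anosov piece, for instance if $f$ is a Dehn twist, then $\rho_r(f)$ has finite order for all $r$.
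\item If $f$ has a pseudo-Anosov piece, then $\rho_r(f)$ has spectral radius greater than $1$ for all $r\gg0$.
\end{enumerate}
\end{thm}

These representations are built from finite covers. Let $K\leq\pi$ have finite index. The \emph{elevation} of $g\in\pi$ to $K$ is the least positive power of $g$ lying in $K$. The \emph{simple loop homology} $H_1^s(K,\Q)\subseteq H_1(K,\Q)$ is the span of the elevations of simple elements, and we put
\[\cN(K)=H_1(K,\Q)/H_1^s(K,\Q).\]
Malestein--Putman \cite{MP} and Klukowski \cite{Klukowski} showed that $\cN(K)$ can be nonzero. The next two theorems say that these spaces detect every pseudo-Anosov piece and every non-simple loop.

\begin{thm}\label{thm:radius}
Suppose that $f\in\Mod(S)$ has a pseudo-Anosov piece, and let $\varphi\in\Aut(\pi)$ represent $f$. There is a finite index characteristic subgroup $K\leq\pi$ such that $\varphi$ acts on $\cN(K)$ with spectral radius greater than $1$.
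\end{thm}

\begin{thm}\label{thm:homology}
An element $\gamma\in\pi$ is a power of a simple element if and only if, for every finite index normal subgroup $K\leq\pi$, the class of the elevation of $\gamma$ lies in $H_1^s(K,\Q)$.
\end{thm}

Theorem \ref{thm:radius} remains true if one also divides out the elevations of any finite number of mapping class group orbits of curves; see Theorem \ref{thm:admissible}.

To prove it, we look for an expanding eigenvalue on cohomology twisted by a finite image representation in which elevations of simple loops fix no nonzero vector. Fixed vectors can be removed by tensoring with a suitable representation of a $p$-group. The difficulty is that tensoring changes the eigenvalues, which could all become roots of unity. We therefore introduce a one-parameter family of twists, and show that if no member has an expanding eigenvalue, then the periodic trajectories of the mapping torus have a bounded number of homological slopes. The bound comes from a divisibility argument and does not depend on the $p$-group (Proposition \ref{prop:slopes}). A pseudo-Anosov map has infinitely many slopes after passing to a finite cover.

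\subsection{Notes and references}
The representations of \cite{KS} are quantum $\mathrm{SO}(3)$ representations restricted to a point-pushing subgroup, and we borrow from that paper the use of the Birman exact sequence. It is also shown there that simple loop homology can be a proper subgroup of integral homology. The rational statement is due to Malestein--Putman \cite{MP} for surfaces with boundary and to Klukowski \cite{Klukowski} for closed surfaces. Both papers treat finite unions of automorphism orbits and deduce integral representations with infinite image, but neither prescribes an element of infinite order. They use a fixed vector criterion of Farb--Hensel \cite{FH} together with a construction of $p$-groups. Proposition \ref{prop:pgroup} is a form of their construction.

Andersen, Masbaum, and Ueno \cite{AMU} conjectured that a mapping class with a pseudo-Anosov piece has infinite order in the quantum representations of all large levels. Known cases include certain point-pushing maps \cite{KS,MS}, monodromies of certain fibered links \cite{DK}, and, at prime levels, the derived subgroup of the Johnson kernel \cite{Detcherry}. We do not prove this conjecture. Theorem \ref{thm:mcg} establishes its conclusion, for all mapping classes, in a different sequence of representations. Our method does not allow us to prescribe the order of the Dehn twists, and we give no bound on the dimension needed to detect a given element. For the structure of the abstract quotients by powers of simple loops and of Dehn twists, see \cite{CSW} and the references there.

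With $H_1(K,\Q)$ in place of $\cN(K)$, Theorem \ref{thm:radius} is McMullen's conjecture, proved by Liu \cite{Liu} and, for surfaces with boundary, by Hadari \cite{Hadari}. We do not use their theorem, so our argument also gives a short proof of it. Several ideas come from that circle of work. The link with Mahler measure is due to Sun \cite{Sun}, and the strategy of counting homology directions is Liu's \cite{Liu}. Conjugacy separability is used to isolate periodic trajectories in \cite{Liu2}. Finally, the proof of Theorem \ref{thm:homology} starts from the fact that algebraic intersection numbers in finite covers detect non-simple curves; see Boggi--Zalesskii \cite{BZ}.

\section{Background}
\subsection{Elevations}
We use two forms of Scott's theorem \cite{Scott} (see also \cite{LR}). If $H\leq\pi$ is finitely generated, then every compact subset of the corresponding cover of $S$ embeds in an intermediate finite cover, and $H$ is a retract of a finite index subgroup of $\pi$.

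Let $\cA\leq\Aut(\pi)$ be the preimage of the image of $\Mod(S)$ in $\Out(\pi)$. Call a set $\cO\subset\pi\setminus\{1\}$ \emph{admissible} if it contains the simple elements and is a finite union of $\cA$-orbits. The set of simple elements is admissible \cite[Section 1.3]{FM}. For $K\leq\pi$ of finite index, let $\cN^{\cO}(K)$ be the quotient of $H_1(K,\Q)$ by the span of the elevations of elements of $\cO$. If $K$ is characteristic, then $\cA$ acts on this space.

\begin{lem}\label{lem:monotone}
Let $K'\leq K\leq\pi$ have finite index. Inclusion induces a surjection $\cN^{\cO}(K')\to\cN^{\cO}(K)$, which sends the elevation of any $g\in\pi$ to a positive multiple of its elevation to $K$. It is $\cA$-equivariant if both subgroups are characteristic.
\end{lem}
\begin{proof}
The map $H_1(K',\Q)\to H_1(K,\Q)$ is onto, and the elevation of $g$ to $K'$ is a positive power of its elevation to $K$.
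\end{proof}

\begin{lem}\label{lem:nonzero}
Let $\cO$ be admissible. There is a finite index subgroup $K_0\leq\pi$ with the following property. If $K\leq K_0$ has finite index, then for all sufficiently large primes $p$, the elevation to $K$ of every element of $\cO$ is nonzero in $H_1(K,\F_p)$.
\end{lem}
\begin{proof}
Let $g_1,\dots,g_l$ represent the orbits in $\cO$. Each $\langle g_i\rangle$ is a retract of a finite index subgroup. Let $K_0$ be a finite index characteristic subgroup contained in all of these. The elevation of $g_i$ has infinite order in $H_1(K_0,\Z)$, so it is nonzero modulo all large $p$. Applying automorphisms, the same holds for all of $\cO$, with the same primes. The elevation of an element to $K$ is the $j$th power of its elevation to $K_0$, for some $1\leq j\leq[K_0:K]$. It therefore suffices to require also that $p>[K_0:K]$.
\end{proof}

\subsection{From finite covers to representations of mapping class groups}\label{ss:reps}
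Let $K\leq\pi$ be characteristic of finite index. Inner automorphisms act on $\cN^{\cO}(K)$ through the finite group $\pi/K$. If $\varphi,\varphi'\in\cA$ represent the same mapping class, then $\varphi^m$ and $\varphi'^m$ differ by an inner automorphism for every $m$. By Gelfand's formula, the spectral radius on $\cN^{\cO}(K)$ thus depends only on the mapping class.

Inner automorphisms act trivially on the $\cA$-module
\[\Q\oplus\bigl(\cN(K)\otimes\cN(K)\bigr)^{\pi/K},\]
where the trivial summand only serves to make it nonzero. Integral homology provides an invariant lattice. We obtain a representation $\rho_K\colon\Mod(S)\to\GL_d(\Z)$, which factors through the image of $\Mod(S)$ in $\Out(\pi)$.

\begin{lem}\label{lem:reps}
Every Dehn twist $T$ satisfies $\rho_K(T)^{[\pi:K]}=I$. If a representative $\varphi$ of $f$ has spectral radius greater than $1$ on $\cN(K)$, then so does $\rho_K(f)$.
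\end{lem}
\begin{proof}
Let $T$ be the twist about $c$. Each component of the preimage of $c$ covers $c$ with degree dividing $[\pi:K]$. Hence $T^{[\pi:K]}$ lifts to a multitwist about these components. This multitwist changes any homology class by a combination of elevations of $c$, so it acts trivially on $\cN(K)$.

Now let $\lambda$ be an eigenvalue of $\varphi$ with $|\lambda|>1$, and choose $m\geq1$ so that $\varphi^m$ acts trivially on $\pi/K$. The $\lambda^m$-eigenspace $V\subseteq\cN(K)\otimes\C$ of $\varphi^m$ is then a representation of $\pi/K$. Its complex conjugate $\overline V$ is isomorphic to its dual, so $(V\otimes\overline V)^{\pi/K}\neq0$. On this subspace, $\varphi^m$ acts by $|\lambda|^{2m}$.
\end{proof}

\subsection{Periodic trajectories and traces}\label{ss:traces}
Let $h$ be an orientation-preserving pseudo-Anosov homeomorphism of a closed connected surface $X$. Let $M$ be its mapping torus, and let $\deg\colon\pi_1(M)\to\Z$ be induced by the fibration. Under the suspension flow, a fixed point $y$ of $h^m$ traces out a loop $\gamma_{y,m}$ of degree $m\geq 1$, called a \emph{periodic trajectory}. The \emph{Reidemeister trace}
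\[L_m=\sum_{h^m(y)=y}\ind(h^m,y)\,[\gamma_{y,m}]\]
lies in the free abelian group on the conjugacy classes of $\pi_1(M)$. We need the following known facts.

\begin{thm}\label{thm:facts}
With this notation:
\begin{enumerate}
\item Every $[\gamma_{y,m}]$ has nonzero coefficient in $L_m$.
\item The rays through the homology classes of periodic trajectories are dense in a convex cone with nonempty interior in $H_1(M,\R)$.
\item Some finite cover of $M$ has first Betti number at least $2$.
\item Nonconjugate elements of $\pi_1(M)$ remain nonconjugate in some finite quotient.
\end{enumerate}
\end{thm}

For (1), distinct fixed points of $h^m$ lie in distinct Nielsen classes and have nonzero index \cite{JG}. The terms of $L_m$ with a given conjugacy class therefore come from a single $h$-orbit \cite[Section 1]{Jiang}, along which the index is constant. Item (2) is due to Fried \cite{Fried1,Fried2}; see also \cite[Section 1]{Liu}. Item (3) follows from Thurston's hyperbolization theorem and Agol's theorem \cite{Agol}, and (4) is proved in \cite{HWZ}.

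The trace $L_m$ is a homotopy invariant and can be computed by Fox calculus. Suppose that $X$ is obtained from a surface $Y$ by capping off its boundary with disks $D_1,\dots,D_b$, where $b\geq1$. Suppose also that $f$ is a homeomorphism of $X$ which is isotopic to $h$ and is the identity on each $D_i$. With a basepoint on $\partial Y$, the map $f$ induces an automorphism $\varphi$ of the free group $F=\pi_1(Y)$. Choose a basis $a_1,\dots,a_n$ of $F$, and set
\begin{equation}\label{eq:A}
\Pi=\langle F,\tau\mid\tau^{-1}a\tau=\varphi(a)\text{ for }a\in F\rangle,\qquad
A=\Bigl(\tau\,\frac{\partial\varphi(a_i)}{\partial a_j}\Bigr)_{i,j}\in M_n(\Z\Pi).
\end{equation}
By the chain rule, $A^m$ has entries $\tau^m\,\partial\varphi^m(a_i)/\partial a_j$. There is a natural surjection $\Pi\to\pi_1(M)$. The surface $X$ is homotopy equivalent to a complex with one vertex, the edges $a_i$, and the faces $D_i$. For this complex, Reidemeister's trace formula \cite[Section 1]{Jiang} reads
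\begin{equation}\label{eq:trace}
L_m=[\tau^m]-[\tr A^m]+\sum_{i=1}^b[\tau_i^m].
\end{equation}
Here $\tau_i$ is the degree one loop traced out by a point of $D_i$, and brackets denote conjugacy classes in $\pi_1(M)$, extended linearly.

\section{Eigenvalues off the unit circle}
In this section $p$ is a prime and $\zeta$ is a primitive $p$th root of unity.

\subsection{Representations without fixed vectors}
The next proposition follows from the constructions of \cite{MP} for free groups and of \cite{Klukowski} for closed surfaces and odd $p$. We give a short direct proof. Its lifting step is the argument behind the vanishing of Massey products for Demushkin groups; compare \cite{PS}.

\begin{prop}\label{prop:pgroup}
Let $K\leq\pi$ have finite index, and let $\cL$ be a set of lines in $V=H_1(K,\F_p)$. There are powers $q$ and $w$ of $p$ and a representation $W\colon K\to\GL_w(\Z[\zeta])$, whose image is a finite $p$-group, such that for $u\in K$:
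\begin{enumerate}
\item If $[u]$ spans a line in $\cL$, then $W(u)^q=\zeta^jI$ for some $j\not\equiv0\pmod p$.
\item Otherwise, $W(u)^q=I$.
\end{enumerate}
\end{prop}
\begin{proof}
If $K$ is free, let $\omega$ be the zero form on $V^*$. Otherwise, $K$ has generators $a_i,b_i$ and one relator $R=\prod_i[a_i,b_i]$, and we put
\[\omega(\ell,\ell')=\sum_i\bigl(\ell(a_i)\ell'(b_i)-\ell(b_i)\ell'(a_i)\bigr).\]
In this case $\omega$ is symplectic and $\dim V^*\geq4$.

Let $v$ span a line in $\cL$, and let $\Lambda=\{\ell\in V^*:\ell(v)=1\}$. We claim that any $\ell,\ell'\in\Lambda$ are joined by a sequence in $\Lambda$ whose consecutive terms are $\omega$-orthogonal. We may assume $\omega(\ell,\ell')\neq0$, so that $B=\langle\ell,\ell'\rangle^\perp$ is a nonzero symplectic space. If some $\mu\in B$ has $\mu(v)=1$, use $\ell,\mu,\ell'$. If not, then $B$ annihilates $v$. Choose $\mu,\mu'\in B$ with $\omega(\mu,\mu')=-\omega(\ell,\ell')$ and use $\ell,\ \ell+\mu,\ \ell'+\mu',\ \ell'$.

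Since terms may be repeated, for every large power $q$ of $p$ there is a sequence $\ell_1,\dots,\ell_q$ which exhausts $\Lambda$ and satisfies $\omega(\ell_j,\ell_{j+1})=0$. Fix one $q$ which works for all lines in $\cL$. The function $\delta=\ell_1\cdots\ell_q$ on $V$ is nonzero precisely at the nonzero multiples of $v$.

Let $\fn$ be the algebra of strictly upper triangular matrices of size $q+1$ over $\F_p$. Write $\se_{i,j}$ for the matrix units and $\fn_d$ for the span of the $\se_{j,j+d}$. We construct a homomorphism $\nu\colon K\to1+\fn$ whose $(j,j+1)$ entry is $\ell_j$. For each generator $c$, put $X_c=\sum_j\ell_j(c)\se_{j,j+1}$ and start with $\nu(c)=1+X_c$. If $K$ is free, we are done. Otherwise, the $(j,j+2)$ entry of $\nu(R)$ is $\omega(\ell_j,\ell_{j+1})=0$, so $\nu(R)\in1+\fn^3$.

Suppose inductively that $\nu(R)\in1+\fn^d$, with $d\geq3$. Adding $Z_c\in\fn_{d-1}$ to each $\nu(c)$ changes $\nu(R)$, modulo $\fn^{d+1}$, by the sum of Lie brackets
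\[\sum_i\bigl([Z_{a_i},X_{b_i}]+[X_{a_i},Z_{b_i}]\bigr).\]
These sums fill $\fn_d$. Indeed,
\[[X_c,\se_{j+1,j+d}]=\ell_j(c)\,\se_{j,j+d}-\ell_{j+d}(c)\,\se_{j+1,j+d+1},\]
where the last term is absent if $j+d=q+1$. Since $\ell_j\neq0$, descending induction on $j$ produces every $\se_{j,j+d}$. We can thus arrange that $\nu(R)\in1+\fn^{d+1}$, and eventually that $\nu(R)=1$.

In characteristic $p$ we have
\[\nu(u)^q=1+(\nu(u)-1)^q=1+\delta([u])\,\se_{1,q+1}.\]
Induce the central character $1+j\,\se_{1,q+1}\mapsto\zeta^j$ up to the $p$-group $1+\fn$, and compose with $\nu$. This gives a monomial representation of $K$ over $\Z[\zeta]$, of $p$-power dimension, in which $u^q$ acts as the scalar $\zeta^{\delta([u])}$. Let $W$ be the tensor product of these representations over the lines in $\cL$.
\end{proof}

\subsection{Counting slopes}
This subsection is purely algebraic. Let $\Pi$ be a group equipped with homomorphisms $\deg,\psi\colon\Pi\to\Z$ and $\kappa\colon\Pi\to G$, where $G$ is finite. Let $A\in M_n(\Z\Pi)$ be a matrix whose entries are combinations of elements of degree one. Write $\Pi_e=\deg^{-1}(e\Z)$. Applying a representation $E$ of $\Pi_e$ to the entries of $A^e$ gives a block matrix $E(A^e)$. We write $\reg$ for the regular representation of $G$ composed with $\kappa$, and $x^\psi$ for the character $g\mapsto x^{\psi(g)}$.

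For $m\geq1$, $k\in\Z$, and a conjugacy class $C\subseteq G$, let $c(m,k,C)$ be the sum of the coefficients in $\tr A^m$ of all $g\in\Pi$ with $\psi(g)=k$ and $\kappa(g)\in C$. If $c(m,k,C)\neq0$, we call the rational number $k/m$ a \emph{visible slope}.

\begin{prop}\label{prop:slopes}
Suppose that there are more than $n$ visible slopes. Then all sufficiently large primes $p$ have the following property. Let $e\geq1$, let $w$ be a power of $p$, and let $W\colon\Pi_e\to\GL_w(\Z[\zeta])$ be a representation whose image is a finite $p$-group. Then there are a Galois conjugate $W^\sigma$ of $W$ and a root of unity $\xi$ of order prime to $p$ such that
\[(\reg\otimes\xi^\psi\otimes W^\sigma)(A^e)\]
has spectral radius greater than $1$.
\end{prop}
\begin{proof}
Choose $n+1$ nonzero integers $c(m,k,C)$ with distinct slopes $k/m$. Let $p$ divide none of them and not divide $|G|$. Put
\[B(x)=(\reg\otimes x^\psi\otimes W)(A^e),\]
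a matrix of size $n|G|w$ over $\Z[\zeta][x^{\pm1}]$, and suppose that the conclusion fails.

\smallskip\noindent\emph{The eigenvalues are monomials.}
Roots of unity of order prime to $p$ are dense in the unit circle. Hence, whenever $|x|=1$, all roots in $t$ of
\[\Delta(x,t)=\prod_{\sigma\in\mathrm{Gal}(\Q(\zeta)/\Q)}\det\bigl(tI-B^\sigma(x)\bigr)\in\Z[x^{\pm1},t]\]
lie in the closed unit disk. Since $\Delta$ is monic in $t$, Jensen's formula shows that its Mahler measure is $1$. By Boyd's theorem \cite{Boyd}, an integral Laurent polynomial of Mahler measure $1$ is, up to sign and a monomial factor, a product of cyclotomic polynomials evaluated at monomials. Therefore
\begin{equation}\label{eq:factor}
\det\bigl(tI-B(x)\bigr)=t^{D}\prod_j(t-\epsilon_jx^{v_j}),
\end{equation}
where $D\geq0$, the $\epsilon_j$ are roots of unity, and $v_j\in\Q$. This identity holds over the group ring $\overline\Z[x^\Q]$, where $\overline\Z$ is the ring of algebraic integers. Let $n_v$ be the number of indices $j$ with $v_j=v$.

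\smallskip\noindent\emph{Each $n_v$ is divisible by $|G|$.}
Choose $l\geq1$ with $\epsilon_j^l=1$ and $lv_j\in\Z$ for all $j$. Then
\[\tr B(x)^l=\sum_vn_vx^{lv}.\]
On the other hand, the character of $\reg$ takes only the values $0$ and $|G|$, so every coefficient of this trace lies in $|G|\cdot\Z[\zeta]$. Hence $|G|$ divides $n_v$.

\smallskip\noindent\emph{Each $n_v$ is divisible by $w$.}
Reduce along a ring homomorphism $\overline\Z\to\overline\F_p$. A $p$-group of matrices in characteristic $p$ is conjugate to a unitriangular group. The reduction of $B(x)$ is therefore conjugate to a block triangular matrix with $w$ diagonal blocks equal to $B_0^e$, where $B_0$ is the reduction of $(\reg\otimes x^\psi)(A)$. Thus the reduction of \eqref{eq:factor} is $\det(tI-B_0^e)^w$, and each of its roots has multiplicity divisible by $w$. The $\epsilon_j$ have nonzero reductions, so the roots with exponent $v$ still number $n_v$. Hence $w$ divides $n_v$.

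\smallskip\noindent\emph{There are too few slopes.}
The integers $|G|$ and $w$ are coprime, and $\sum_vn_v\leq n|G|w$. It follows that the set $\Omega=\{v/e:n_v\neq0\}$ has at most $n$ elements. Taking $e$th roots, we see that every nonzero eigenvalue of $B_0$ has the form $\epsilon x^s$, with $\epsilon\in\overline\F_p$ and $s\in\Omega$.

Let $V$ be an irreducible representation of $G$ over $\overline\F_p$, with trace function $\chi_V$. As $p\nmid|G|$, it is a summand of the regular representation. So the eigenvalues of $(V\otimes x^\psi)(A)$ are among those of $B_0$, and
\[\tr\,(V\otimes x^\psi)(A^m)=\sum_k\Bigl(\sum_Cc(m,k,C)\,\chi_V(C)\Bigr)x^k\]
involves only powers $x^k$ with $k/m\in\Omega$. Again because $p\nmid|G|$, the $\chi_V$ span the $\overline\F_p$-valued class functions on $G$. Hence $p$ divides $c(m,k,C)$ whenever $k/m\notin\Omega$. By the choice of $p$, the set $\Omega$ then has at least $n+1$ elements, a contradiction.
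\end{proof}

\subsection{Slopes of pseudo-Anosov maps}
We now check that the hypothesis of Proposition \ref{prop:slopes} can be met in the setting of Subsection \ref{ss:traces}.

\begin{lem}\label{lem:many}
Let $\Pi$ and $A$ be as in \eqref{eq:A}, and suppose that $b_1(M)\geq2$. There are homomorphisms $\psi$ and $\kappa$, both factoring through $\pi_1(M)$, for which $A$ has more than $n$ visible slopes.
\end{lem}
\begin{proof}
Choose $\psi\in H^1(M,\Z)$ linearly independent from $\deg$. By Theorem \ref{thm:facts}(2), the homology classes of periodic trajectories do not lie in finitely many hyperplanes. So $\psi/\deg$ takes infinitely many values on them. Choose trajectories $\gamma_0,\dots,\gamma_n$, of degrees $m_0,\dots,m_n$, on which these values are distinct and differ from $\psi(\tau),\psi(\tau_1),\dots,\psi(\tau_b)$. By Theorem \ref{thm:facts}(1) and \eqref{eq:trace}, the class $[\gamma_i]$ has nonzero coefficient in $[\tr A^{m_i}]$.

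By Theorem \ref{thm:facts}(4), there is a finite quotient $\kappa\colon\pi_1(M)\to G$ in which the finitely many conjugacy classes occurring in these $n+1$ traces remain distinct. If $C_i$ is the class of $\kappa(\gamma_i)$, then $c(m_i,\psi(\gamma_i),C_i)$ is the coefficient of $[\gamma_i]$, which is nonzero.
\end{proof}

\section{Simple loop homology of finite covers}
\subsection{Mapping classes with a pseudo-Anosov piece}
Theorem \ref{thm:radius} is the case of the following result in which $\cO$ is the set of simple elements.

\begin{thm}\label{thm:admissible}
Let $\cO$ be admissible, and let $\varphi\in\cA$ represent a mapping class $f$ with a pseudo-Anosov piece. Then $\varphi$ has spectral radius greater than $1$ on $\cN^{\cO}(K')$ for some finite index characteristic subgroup $K'\leq\pi$.
\end{thm}
\begin{proof}
We are free to replace $f$ by a positive power and to change its representative. We may therefore assume that $f$ is a homeomorphism which preserves a connected essential subsurface $\Sigma\subseteq S$, is the identity on $\partial\Sigma$, and is isotopic on the interior of $\Sigma$ to a pseudo-Anosov map of this punctured surface. Put the basepoint on $\partial\Sigma$. If $\Sigma=S$ is closed, isotope $f$ to be the identity on a disk $D$, and put the basepoint on $\partial D$ instead. Let $\varphi$ be the induced automorphism of $\pi$. For any finite cover of $\Sigma$, some power of $f$ has a lift which is the identity over $\partial\Sigma$, or over $D$ in the closed case. We always use these lifts.

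\smallskip\noindent\emph{Step 1: Passing to a closed surface with $b_1(M)\geq2$.}
Let $K_0$ be given by Lemma \ref{lem:nonzero}. By residual finiteness, there is a finite cover $\Sigma_0\to\Sigma$ with $\pi_1(\Sigma_0)\leq K_0$ which has degree at least $3$ on each boundary component. The lifted foliations have at least three prongs at each puncture. Cap off $\partial\Sigma_0$ to obtain a closed surface $X_0$, and extend the lift of a power of $f$ by the identity. The resulting map of $X_0$ is isotopic to a pseudo-Anosov map.

Every finite cover of its mapping torus is finitely covered by the mapping torus of a lift of a power. By Theorem \ref{thm:facts}(3), after replacing $f$ by a further power, we thus find a finite cover $X\to X_0$ such that the mapping torus $M$ of the lifted map has $b_1(M)\geq2$.

Let $\Sigma_1\subseteq X$ be the preimage of $\Sigma_0$. Put $Y=\Sigma_1$ if $\Sigma$ has boundary. Otherwise, let $Y$ be $\Sigma_1$ minus the interior of the lift of $D$ at the basepoint. We are now in the setting of Subsection \ref{ss:traces}, with maps
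\[F=\pi_1(Y)\longrightarrow\pi_1(\Sigma_1)\longrightarrow\pi_1(X)\leq\pi_1(M).\]
We also write $\varphi$ for the induced automorphism of $F$. Define $\Pi$ and $A$ by \eqref{eq:A}, and take $\psi$ and $\kappa\colon\pi_1(M)\to G$ from Lemma \ref{lem:many}.

\smallskip\noindent\emph{Step 2: Choosing the coefficients.}
Choose a finite index subgroup $K\leq K_0$ containing $\pi_1(\Sigma_1)$ and admitting a retraction $\theta\colon K\to\pi_1(\Sigma_1)$. The torsion-free group $K\cap\pi_1(\Sigma)$ retracts onto its finite index subgroup $\pi_1(\Sigma_1)$, so the two are equal. Thus $\Sigma_1$ is a component of the preimage of $\Sigma$ in the cover $S_K$ corresponding to $K$.

Choose a prime $p\nmid|G|$ which is large enough for Proposition \ref{prop:slopes}, and for Lemma \ref{lem:nonzero} applied to $K$. Let $W$ and $q$ be given by Proposition \ref{prop:pgroup}, with $\cL$ the set of all lines in $H_1(K,\F_p)$. The kernel of $W$ contains a finite index characteristic subgroup of $\pi$, and some power $\varphi^e$ acts trivially on the corresponding quotient. Then $\varphi^e(K)=K$ and $W\circ\varphi^e=W$. So the pullback of $W$ to $F$ extends to $\Pi_e=F\rtimes\langle\tau^e\rangle$ by $W(\tau^e)=I$. Proposition \ref{prop:slopes} now provides a finite image representation
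\[E_0=U\otimes W^\sigma,\qquad U=\reg\otimes\xi^\psi,\]
of $\Pi_e$ such that $E_0(A^e)$ has spectral radius greater than $1$.

The representation $U$ is defined on $\pi_1(M)$, and hence on $\pi_1(\Sigma_1)$. Define a representation of $K$ by
\[E=(U\circ\theta)\otimes W^\sigma.\]
It has finite image and agrees with $E_0$ on $F$. The order $o$ of the image of $U$ is prime to $p$. If $u$ is the elevation to $K$ of an element of $\cO$, then $[u]\neq0$ in $H_1(K,\F_p)$, so $E(u)^{oq}$ is a scalar different from $1$. Consequently,
\begin{equation}\label{eq:nofixed}
E(u)-I\text{ is invertible whenever $u$ is the elevation to $K$ of an element of $\cO$.}
\end{equation}

\smallskip\noindent\emph{Step 3: An expanding eigenvalue on $H^1(K,E)$.}
Let $K'\leq\ker E$ be a finite index characteristic subgroup of $\pi$. Choose a positive multiple $m$ of $e$ such that $E_0(\tau^m)=I$ and $\varphi^m$ acts trivially on $\pi/K'$. Then $E\circ\varphi^m=E$. So precomposition with $\varphi^m$ acts on the $E$-valued cocycles of $F$, of $\pi_1(\Sigma_1)$, and of $K$, and it fixes all coboundaries.

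A cocycle $c$ on $F$ is freely determined by its values on the basis, through the formula $c(a)=\sum_j(\partial a/\partial a_j)\,c(a_j)$. In these coordinates, precomposition with $\varphi^m$ is the matrix $E_0(A^m)$. Hence there is a nonzero cocycle $c$ on $F$ with
\[c\circ\varphi^m=\lambda c,\qquad|\lambda|>1.\]
It is not a coboundary, since $\lambda\neq1$. We claim that $\lambda$ is an eigenvalue of $\varphi^m$ on $H^1(K,E)$.

If $\Sigma$ is closed, then $K=\pi_1(\Sigma_1)$ is the quotient of $F$ by the normal closure of the boundary word $R$. Since $\varphi(R)=R$, we have $c(R)=\lambda c(R)$, and so $c(R)=0$. As $R$ acts trivially in $E$, the cocycle $c$ descends to $K$, proving the claim.

If $\Sigma$ has boundary, then $F=\pi_1(\Sigma_1)$. Every boundary circle of $\Sigma_1\subseteq S_K$ represents the elevation of a simple element. By \eqref{eq:nofixed}, its cohomology with coefficients in $E$ vanishes. The Mayer--Vietoris sequence shows that the restriction map $H^1(K,E)\to H^1(F,E)$ is onto. It is also $\varphi^m$-equivariant, so the claim holds in this case too.

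\smallskip\noindent\emph{Step 4: Returning to homology.}
Restriction from $K$ to $K'$ is injective on $H^1$, by transfer. Since $K'$ acts trivially in $E$, a $\lambda$-eigenclass restricts to a nonzero $K$-equivariant homomorphism
\[\eta\colon H_1(K',\Q)\to E,\qquad\eta\circ\varphi^m=\lambda\eta.\]
Let $g\in\cO$, and let $u$ and $u'$ be its elevations to $K$ and $K'$. Since $u$ commutes with $u'$, the vector $\eta([u'])$ is fixed by $E(u)$. It is therefore zero, by \eqref{eq:nofixed}. Thus $\eta$ factors through $\cN^{\cO}(K')$, and $\lambda$ is an eigenvalue of $\varphi^m$ on that space.
\end{proof}

\subsection{Non-simple loops}
For Theorem \ref{thm:homology}, we construct a deck transformation which fixes simple loop homology and moves the class of an elevation of $\gamma$.

\begin{proof}[Proof of Theorem \ref{thm:homology}]
One direction is immediate. For the other, suppose that $\gamma$ is not a power of a simple element. After replacing $\gamma$ by a root, we may assume that it is not a proper power.

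Give $S$ a hyperbolic metric with geodesic boundary. The geodesic representing $\gamma$ is not simple, so the axes of $\gamma$ and $\beta=g\gamma g^{-1}$ cross for some $g\in\pi$. For large $m$, the elements $\gamma^m$ and $\beta^m$ generate a Schottky group whose convex core is a one-holed torus. In this torus, the two axes project to simple closed geodesics meeting once. By Scott's theorem, the torus embeds in a finite cover $S_1\to S$.

Let $K_0$ be given by Lemma \ref{lem:nonzero} for the set of simple elements. Choose a proper normal subgroup $K$ of finite index in $\pi$, contained in $K_0\cap\pi_1(S_1)$. Let $S_K$ be the corresponding cover, and let $a$ be the elevation of $\gamma$ to $K$. The geodesics of $a$ and $gag^{-1}$ in $S_K$ lie over the two geodesics in the torus. They are therefore simple, and all their crossings have the same sign. They do cross, because the axes do. Hence the algebraic intersection number $\langle[a],g[a]\rangle$ is nonzero. Let $p$ be a prime which does not divide this number and is large enough for Lemma \ref{lem:nonzero}.

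If $u$ is the elevation to $K$ of a simple element, then $\langle[u],g[u]\rangle=0$, because two components of the preimage of a simple curve are equal or disjoint. Also, $[u]\neq0$ in $H_1(K,\F_p)$. It follows that $[u]$ does not lie on the line $\F_p[a]$.

Apply Proposition \ref{prop:pgroup} to the set of all lines other than $\F_p[a]$. Let $P$ and $K'$ be the image and the kernel of
\[K\to\GL_w(\Z[\zeta])\times H_1(K,\Z/q),\qquad u\mapsto(W(u),[u]),\]
and let $z=(\zeta I,0)$. If $u\in K$ satisfies $[u]\notin\F_p[a]$, then $u^q$ maps to a generator of $\langle z\rangle$. So $z$ is a central element of $P$, and it is a power of the image of every such $u$. Since $u$ fixes the class of its own elevation to $K'$, we conclude that $z$ acts trivially on $H_1^s(K',\Q)$.

On the other hand, $a^q$ maps trivially to $P$, and $a$ has order exactly $q$ in $H_1(K,\Z/q)$. Hence $z$ is not a power of the image of $a$. Let $\alpha\subset S_K$ be the geodesic of $a$, and let $\alpha'$ be a component of its preimage in $S_{K'}$. We have just shown that $z\alpha'\neq\alpha'$.

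The curve $\alpha$ has nonzero algebraic intersection with a closed curve, so it is nonseparating. Thus the image of $H_1(S_K\setminus\alpha,\F_p)$ has codimension one in $H_1(K,\F_p)$. The latter has dimension at least $3$, since $\chi(S_K)\leq-2$. So $S_K\setminus\alpha$ contains a loop whose class is not in $\F_p[a]$, and $z$ lies in the image of $\pi_1(S_K\setminus\alpha)$. Being central, $z$ preserves every component of the preimage of $S_K\setminus\alpha$.

Take a short arc crossing $\alpha'$ once, together with its translate by $z$. Corresponding endpoints of the two arcs can be joined without meeting the preimage of $\alpha$. The resulting loop has intersection number $\pm1$ with $\alpha'$ and $\mp1$ with $z\alpha'$. Therefore $z[\alpha']\neq[\alpha']$, and the elevation of $\gamma$ is nonzero in $\cN(K')$. By Lemma \ref{lem:monotone}, the same holds for the normal core of $K'$ in $\pi$.
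\end{proof}

\section{Back to linear representations}
We finish by deducing the results on representations.

\begin{proof}[Proof of Theorem \ref{thm:mcg}]
Let $K_r$ be the intersection of all subgroups of $\pi$ of index at most $r$, and let $\rho_r=\rho_{K_r}$ be as in Subsection \ref{ss:reps}. By Lemma \ref{lem:reps}, Dehn twists have finite order under $\rho_r$. So do multitwists, which are products of commuting twists, and hence so do their roots. This proves (1).

If $f$ has a pseudo-Anosov piece, let $K$ be given by Theorem \ref{thm:radius}. For $r\geq[\pi:K]$ we have $K_r\leq K$. By Lemma \ref{lem:monotone}, the spectral radius on $\cN(K_r)$ exceeds $1$, and Lemma \ref{lem:reps} gives (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:loops}]
Let $x_0$ be an interior point of $S$, and let $S^\circ$ be the complement of an open disk around it. The capping map $\Mod(S^\circ)\to\Mod(S,x_0)$ is onto, and its kernel is generated by a boundary twist. This twist is trivial in $\Out(\pi_1(S^\circ))$, so the representations just constructed for $S^\circ$ descend to $\Mod(S,x_0)$. Compose them with the point-pushing embedding $\Push\colon\pi\to\Mod(S,x_0)$ from the Birman exact sequence \cite[Section 4.2]{FM}.

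If $s$ is simple, then $\Push(s)=T_aT_b^{-1}$, where $a$ and $b$ bound an annulus containing $x_0$. This proves (1). For (2), it suffices by Theorem \ref{thm:mcg} to show that if $\gamma\neq1$ and $\Push(\gamma^m)$ is a multitwist for some $m\geq1$, then $\gamma$ is a power of a simple element. This fact goes back to Kra \cite{Kra}, and we recall an argument.

Write the multitwist with nonzero exponents, using curves which are essential in $S$ and pairwise nonisotopic in $S\setminus\{x_0\}$. It becomes trivial in $\Mod(S)$, where twists about disjoint, nonisotopic essential curves are independent \cite[Section 3.3]{FM}. Two of our curves become isotopic in $S$ only if the complementary component containing $x_0$ is an annulus between them. So the multitwist is a power of $T_aT_b^{-1}$, where $a$ and $b$ bound this annulus. Thus $\gamma^m$ is a nontrivial power of a simple element $s$. The centralizer of such a power is $\langle s\rangle$, so $\gamma\in\langle s\rangle$.
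\end{proof}

If one asks only for infinite order, then the image can be taken to be virtually abelian. The deduction follows the final section of \cite{KS}.

\begin{cor}
If $\gamma\in\pi$ is not a power of a simple element, then there is a representation $\pi\to\GL_d(\Z)$ with virtually abelian image in which all simple elements have finite order and $\gamma$ has infinite order.
\end{cor}
\begin{proof}
By Theorem \ref{thm:homology}, the elevation of $\gamma$ is nonzero in $\cN(K)$ for some finite index normal subgroup $K$. The kernel $J$ of $K\to\cN(K)$ is normal in $\pi$. In $\pi/J$, simple elements have finite order and $\gamma$ does not. The finite index subgroup $K/J$ is free abelian of finite rank, so inducing a faithful integral representation of $K/J$ embeds $\pi/J$ in some $\GL_d(\Z)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Agol} I. Agol. The virtual Haken conjecture. With an appendix by I. Agol, D. Groves, and J. Manning. \emph{Doc. Math.} 18 (2013), 1045--1087.

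\bibitem{AMU} J. E. Andersen, G. Masbaum, and K. Ueno. Topological quantum field theory and the Nielsen--Thurston classification of $M(0,4)$. \emph{Math. Proc. Cambridge Philos. Soc.} 141 (2006).

\bibitem{BZ} M. Boggi and P. Zalesskii. Characterizing closed curves on Riemann surfaces via homology groups of coverings. arXiv:1111.2373.

\bibitem{Boyd} D. W. Boyd. Kronecker's theorem and Lehmer's problem for polynomials in several variables. \emph{J. Number Theory} 13 (1981), 116--121.

\bibitem{CSW} R. Coulon, A. Sisto, and H. Wilton. Power quotients of surface groups and mapping class groups. arXiv:2507.13701.

\bibitem{Detcherry} R. Detcherry. The Andersen--Masbaum--Ueno conjecture for the derived subgroup of the Johnson kernel. arXiv:2603.29397.

\bibitem{DK} R. Detcherry and E. Kalfagianni. Quantum representations and monodromies of fibered links. \emph{Adv. Math.} 351 (2019), 676--701.

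\bibitem{FH} B. Farb and S. Hensel. Finite covers of graphs, their primitive homology, and representation theory. \emph{New York J. Math.} 22 (2016), 1365--1391.

\bibitem{FM} B. Farb and D. Margalit. \emph{A primer on mapping class groups}. Princeton University Press, 2012.

\bibitem{Fried1} D. Fried. Fibrations over $S^1$ with pseudo-Anosov monodromy. In \emph{Travaux de Thurston sur les surfaces}, Ast\'erisque 66--67 (1979), Expos\'e 14.

\bibitem{Fried2} D. Fried. The geometry of cross sections to flows. \emph{Topology} 21 (1982), 353--371.

\bibitem{Hadari} A. Hadari. Homological eigenvalues of lifts of pseudo-Anosov mapping classes to finite covers. \emph{Geom. Topol.} 24 (2020), 1717--1750.

\bibitem{HWZ} E. Hamilton, H. Wilton, and P. Zalesskii. Separability of double cosets and conjugacy classes in $3$-manifold groups. \emph{J. Lond. Math. Soc.} (2) 87 (2013), 269--288.

\bibitem{Jiang} B. Jiang. Estimation of the number of periodic orbits. \emph{Pacific J. Math.} 172 (1996), 151--185.

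\bibitem{JG} B. Jiang and J. Guo. Fixed points of surface diffeomorphisms. \emph{Pacific J. Math.} 160 (1993), 67--89.

\bibitem{Klukowski} A. Klukowski. Simple closed curves, non-kernel homology and Magnus embedding. arXiv:2304.13196.

\bibitem{KS} T. Koberda and R. Santharoubane. Quotients of surface groups and homology of finite covers via quantum representations. \emph{Invent. Math.} 206 (2016), 269--292.

\bibitem{Kra} I. Kra. On the Nielsen--Thurston--Bers type of some self-maps of Riemann surfaces. \emph{Acta Math.} 146 (1981), 231--270.

\bibitem{Liu} Y. Liu. Virtual homological spectral radii for automorphisms of surfaces. \emph{J. Amer. Math. Soc.} 33 (2020), 1167--1227.

\bibitem{Liu2} Y. Liu. Mapping classes are almost determined by their finite quotient actions. \emph{Duke Math. J.} 172 (2023).

\bibitem{LR} D. D. Long and A. W. Reid. Subgroup separability and virtual retractions of groups. \emph{Topology} 47 (2008), 137--159.

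\bibitem{MP} J. Malestein and A. Putman. Simple closed curves, finite covers of surfaces, and power subgroups of $\Out(F_n)$. \emph{Duke Math. J.} 168 (2019), 2701--2726.

\bibitem{MS} J. March\'e and R. Santharoubane. Asymptotics of quantum representations of surface groups. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} (4) 54 (2021).

\bibitem{PS} A. P\'al and E. Szab\'o. The strong Massey vanishing conjecture for fields with virtual cohomological dimension at most $1$. Preprint, 2018.

\bibitem{Scott} P. Scott. Subgroups of surface groups are almost geometric. \emph{J. London Math. Soc.} (2) 17 (1978), 555--565; correction, 32 (1985), 217--220.

\bibitem{Sun} H. Sun. Virtual homological spectral radius and mapping torus of pseudo-Anosov maps. \emph{Proc. Amer. Math. Soc.} 145 (2017), 4551--4560.

\end{thebibliography}
\end{document}
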